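\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Taylor coefficients of Jacobi forms and non-vanishing of $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suitably corrected, the $\nu$-th Taylor coefficient of a Jacobi form lies in a space of cusp forms whose dimension grows linearly in $\nu$. For every non-zero holomorphic Jacobi form of integral weight at least $3$, we prove that this coefficient involves $\nu^{1-o(1)}$ Hecke eigenforms, for almost all $\nu$ of the right parity. The same method shows that, for fixed newforms $f,g$ of equal weight and almost all primes $p$, the central value $L(\frac12,f\times g\times \overline h)$ is non-zero for $p^{2-o(1)}$ newforms $h$ of fixed weight and level dividing $Np^2$. Both exponents are best possible. The proofs are unconditional and use congruences in place of moments of $L$-functions.
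\end{abstract}

\maketitle

\section{Introduction and statement of results}

A good place to begin is the Eichler--Selberg trace formula. For $\lambda>0$, the \emph{Gegenbauer polynomials} are given by
\begin{equation}\label{geg}
\sum_{\nu\ge0}C_\nu^\lambda(t,d)X^\nu:=\left(1-tX+dX^2\right)^{-\lambda}.
\end{equation}
Let $H$ be the Hurwitz class number, with $H(0):=-\frac1{12}$, and let $w\ge4$ be even. With $q:=e^{2\pi i\tau}$ and $\zeta:=e^{2\pi iz}$, the trace formula reads
\begin{equation}\label{trace}
\sum_h h(\tau)=-\frac12\sum_{n\ge1}\sum_{t^2\le4n}H\left(4n-t^2\right)C_{w-2}^1(t,n)q^n-\frac12\sum_{n\ne0}\frac{n^{w-1}q^{n^2}}{1-q^n},
\end{equation}
where $h$ runs through the normalized cuspidal eigenforms of weight $w$ for $\SL_2(\Z)$. The double sum is a corrected Taylor coefficient of the mock Jacobi form $\sum H(4n-t^2)q^n\zeta^t$. The last sum is the generating function of Joyce invariants, which Bringmann \cite{Br} treats alongside the moments of Dyson's rank. She completes both by means of non-holomorphic Jacobi forms and identifies the spaces containing the completions.

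Identity \eqref{trace} says more than that its right-hand side is a cusp form: every eigenform occurs in it. We ask to what extent this is true for Taylor coefficients in general. For $F\in S_w(N,\chi)$, let $r(F)$ be the number of newforms $h$, of level dividing $N$, such that $F$ has a non-zero projection to the $h$-isotypic subspace. Equivalently, $r(F)$ is the dimension of the span of the $T_nF$ with $\gcd(n,N)=1$.

Let $\phi=\sum_{n,t}c(n,t)q^n\zeta^t$ be a holomorphic Jacobi form of weight $k\ge2$ and index $m\in\N$ on $\Gamma_0(N)$ with character $\chi$. Eichler and Zagier \cite[\S3]{EZ} corrected its $\nu$-th Taylor coefficient in $z$ by derivatives of the earlier ones. Up to a non-zero constant, the result for $\nu\ge1$ is
\begin{equation}\label{xi}
\xi_\nu(\phi):=\sum_{n,t}c(n,t)\,C_\nu^{k-1}(t,mn)\,q^n\in S_{k+\nu}(N,\chi).
\end{equation}
It vanishes unless $(-1)^\nu=(-1)^k\chi(-1)$, and trivially $r(\xi_\nu(\phi))\ll\nu$.

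The components of these forms carry arithmetic information. For a cuspidal eigenform $\phi$ of level and index one, Ichino \cite{Ic} expressed the squares of the components of $\phi(0;\tau)$ through central values of $L$-functions of degree $6$. The non-vanishing of such restrictions is studied in \cite{AD,LY}. For a general Jacobi form, we know of no earlier lower bound for $r(\xi_\nu(\phi))$ that grows with $\nu$. Our first result shows that the trivial upper bound has the correct exponent.

\begin{theorem}\label{main}
Let $\phi\ne0$ be a holomorphic Jacobi form of integral weight $k\ge3$ and index $m\in\N$ on $\Gamma_0(N)$ with character $\chi$. There exists $C>0$ such that
\[
r\left(\xi_\nu(\phi)\right)\ge\nu\exp\left(-C(\log\log\nu)^2\right)
\]
for all but $O(\frac X{\log X})$ of the $\nu\le X$ with $(-1)^\nu=(-1)^k\chi(-1)$.
\end{theorem}

\begin{remark}
The theorem is false in weight $2$. For $\phi=\eta(8\tau)^3\sum_{y\in\Z}q^{y^2}\zeta^{2y}$, one finds
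\[
\xi_\nu(\phi)=\sum_{x\ge1,\ y\in\Z}\left(\tfrac{-4}{x}\right)\operatorname{Im}\left((y+ix)^{\nu+1}\right)q^{x^2+y^2},
\]
which is a combination of boundedly many forms with complex multiplication.
\end{remark}

Our second result concerns triple product $L$-functions, normalized to have their center at $\frac12$. Fix newforms $f$ and $g$, and let $h$ have fixed weight and level dividing $Np^2$, with $p$ a large prime. The family $L(s,f\times g\times\overline h)$ has degree $8$, size $\asymp p^2$, and conductor typically $\asymp p^8$. The convexity bound for one central value is thus as large as the whole family. A first moment combined with subconvexity of the type proved in \cite{Hu,Ve} can produce only a small power of $p$ non-zero values. Even a bound of Weyl strength, as known in the archimedean aspect \cite{BJN}, would give only $p^{\frac23-o(1)}$. For prime level, Khan \cite{Kh} obtained non-vanishing for products of a $\GL_3\times\GL_2$ and a $\GL_2$ $L$-function from a first moment. Feigon and Whitehouse \cite{FW} and Guan \cite{Gu} treated triple products in which all three forms have growing level. For the family above we obtain the optimal exponent.

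\begin{theorem}\label{triple}
Let $f$ and $g$ be cuspidal newforms of weight $\kappa\ge1$, of levels dividing $N$, and with characters $\chi_f$ and $\chi_g$. Let $k\ge2\kappa$ be even. For a prime $p$, let $\mathcal N(p)$ be the number of newforms $h$ of weight $k$, level dividing $Np^2$, and character $\chi_f\chi_g$ such that
\[
L\left(\tfrac12,f\times g\times\overline h\right)\ne0.
\]
Then $\mathcal N(p)\gg p$ for every sufficiently large $p$. Moreover, there exists $C>0$ such that
\[
\mathcal N(p)\ge p^2\exp\left(-C(\log\log p)^2\right)
\]
for all but $O(\frac X{(\log X)^2})$ primes $p\le X$.
\end{theorem}

Since $L(s,f\times\overline f\times h)=L(s,\operatorname{Ad}f\times h)L(s,h)$, the choice $g=\overline f$ gives simultaneous non-vanishing.

\begin{corollary}
Let $f$ and $k$ be as in Theorem \ref{triple}. For $p$ in a set of primes of density one, there are $p^{2-o(1)}$ newforms $h$ of weight $k$, level dividing $Np^2$, and trivial character such that $L(\frac12,\operatorname{Ad}f\times h)L(\frac12,h)\ne0$.
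\end{corollary}

\begin{remark}
One expects a positive proportion in both theorems, for all large $\nu$ and $p$. We do not prove this. Our argument is an iteration, and it loses a power of a logarithm at each step.
\end{remark}

Several ingredients are classical. Counting non-zero $L$-values by linear independence of Hecke translates goes back to Merel \cite{Me} and VanderKam \cite{Va}; see \cite{TB} for a recent use of independence of Rankin--Cohen brackets. The congruences \eqref{lucasJ} and \eqref{lucasB} are variants of Schur's congruence for Legendre polynomials \cite{Wa}. Replacing twists by powers of $q\frac{d}{dq}$ is standard in the $p$-adic theory of triple products \cite{HT}. What appears to be new is that these tools give a lower bound for $r(\xi_\nu)$ which improves itself under iteration.

Section \ref{prelim} collects facts on Gegenbauer polynomials and on Hecke modules modulo $p$. In Section \ref{idea} we state the key inequality and carry out the iteration. We prove the inequality for Jacobi forms in Section \ref{jac}. In Section \ref{trip} we prove it for Rankin--Cohen brackets and deduce Theorem \ref{triple}.

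\section{Preliminaries}\label{prelim}

We write $F[n]$ for the coefficient of $q^n$ in $F$, and $(x)_n:=x(x+1)\cdots(x+n-1)$.

\subsection{Gegenbauer polynomials}
The following facts can be found in \cite[Chapter 18]{DLMF}. Let $\lambda\in\frac12\N$. The polynomial $C_j^\lambda(t,d)$ lies in $4^{-j}\Z[t,d]$ and has leading term $\frac{(\lambda)_j}{j!}t^j$. It is homogeneous of degree $j$ if $d$ is given degree $2$, and
\begin{equation}\label{rec}
(j+\lambda)\,t\,C_j^\lambda=(j+1)C_{j+1}^\lambda+(j+2\lambda-1)\,d\,C_{j-1}^\lambda .
\end{equation}
The $C_j^\lambda(2x,1)$ are orthogonal on $[-1,1]$ for the weight $(1-x^2)^{\lambda-\frac12}$. In particular, $P_j(x):=C_j^{1/2}(2x,1)$ is the Legendre polynomial and $U_j:=C_j^1$ is the Chebyshev polynomial of the second kind.

\subsection{Jacobi forms and Rankin--Cohen brackets}\label{cases}
We treat two sequences of the shape
\[
\xi_\nu=\sum_{n\ge1}\ \sum_{t^2\le4d(n)}c(n,t)\,C_\nu^\lambda(t,d(n))\,q^n\in S_{w_\nu}(N,\chi)\qquad(\nu\ge1).
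\]
Each comes with a parity $\eps\in\{0,1\}$.

\smallskip\noindent\emph{Case} (J). We take $\xi_\nu=\xi_\nu(\phi)$ with $\phi$ as in Theorem \ref{main}. Thus
\[
\lambda=k-1\ge2,\qquad d(n)=mn,\qquad w_\nu=k+\nu,\qquad(-1)^\eps=(-1)^k\chi(-1).
\]
By the theta decomposition \cite[\S5]{EZ}, the $c(n,t)$ are the coefficients of finitely many holomorphic modular forms of weight $k-\frac12$ on a congruence subgroup. Hence the usual algebraicity properties of such forms \cite{SS} carry over to Jacobi forms. In particular, we can write $\phi=\sum x_i\phi_i$, where the $\phi_i\neq0$ have algebraic coefficients and the $x_i$ are linearly independent over $\overline\Q$. The isotypic projections are defined over $\overline\Q$, so $r(\xi_\nu(\phi))\ge r(\xi_\nu(\phi_1))$. After scaling, we may therefore assume that the $c(n,t)$ are algebraic integers.

\smallskip\noindent\emph{Case} (B). For $f,g$ as in Theorem \ref{triple}, we take
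\[
\lambda=\kappa-\tfrac12,\qquad d(n)=n^2,\qquad w_\nu=2\kappa+2\nu,\qquad\eps=0,\qquad\chi=\chi_f\chi_g.
\]
We put $c(n_1+n_2,2(n_2-n_1)):=f[n_1]g[n_2]$, all other $c(n,t)$ being zero. Then $\xi_\nu$ is a non-zero multiple of the Rankin--Cohen bracket \cite{Co,Za}
\begin{equation}\label{RC}
[f,g]_\nu=\sum_{s=0}^\nu(-1)^s\binom{\kappa+\nu-1}{\nu-s}\binom{\kappa+\nu-1}{s}D^sf\,D^{\nu-s}g,\qquad D:=q\frac d{dq}.
\end{equation}
Here $\xi_0=fg$ is a cusp form as well.

\smallskip
In both cases, the $c(n,t)$ and the values of $\chi$ are integers of a number field $K$, and all conjugates of the $c(n,t)$ are polynomially bounded in $n$. There also exist $n_0\ge1$ and $t_0$ with
\[
c(n_0,t_0)+(-1)^\eps c(n_0,-t_0)\ne0.
\]
We abbreviate $r(\nu):=r(\xi_\nu)$. All constants may depend on the sequence.

For each prime $p\nmid 2N$, fix a prime of $\overline\Q$ above $p$, with residue field $\overline\F_p$. We denote the reduction of a series $F$ by $\widetilde F$. The next lemma starts the iteration.

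\begin{lemma}\label{seed}
There exists $L\in\N$ such that any $2L$ consecutive positive integers contain some $j\equiv\eps\pmod2$ with $\xi_j[n_0]\ne0$. If $p$ is sufficiently large and these integers are less than $\frac p4$, then the same holds for $\widetilde\xi_j[n_0]$.
\end{lemma}

\begin{proof}
Let $d:=d(n_0)$, let $L$ be the number of integers $t$ with $t^2\le4d$, and put $c'(t):=c(n_0,t)+(-1)^\eps c(n_0,-t)$. The sum $\sum_tc'(t)C_j^\lambda(t,d)$ equals $2\xi_j[n_0]$ if $j\equiv\eps\pmod 2$, and is zero otherwise. Suppose that it vanishes for $j_0-L<j\le j_0+L$. By \eqref{rec},
\[
\sum_tc'(t)\,t^s\,C_j^\lambda(t,d)=0\qquad\text{for }0\le s<L,\ j\in\{j_0,j_0+1\}.
\]
By Vandermonde's determinant, $C_{j_0}^\lambda(t_0,d)=C_{j_0+1}^\lambda(t_0,d)=0$. Running \eqref{rec} backwards gives $C_0^\lambda=0$, which is false. Under the stated assumptions on $p$, all numbers that we divided by are units modulo $p$.
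\end{proof}

\subsection{Hecke modules modulo $p$}
Let $\T$ be the polynomial ring over $\overline\F_p$ in symbols $T_\ell$, for the primes $\ell\nmid Np$. It acts on $\overline\F_p[[q]]$ \emph{in weight $w$} by
\[
(T_\ell G)[n]=G[\ell n]+\chi(\ell)\ell^{w-1}G[n/\ell].
\]
This action depends only on $w$ modulo $p-1$. For $i\in\Z$, set
\[
\Theta^iG:=\sum_{p\nmid n}n^iG[n]q^n.
\]
Note that $\Theta^0$ removes the terms with $p\mid n$. We have $T_\ell\Theta^i=\ell^i\Theta^iT_\ell$, with weight $w+2i$ on the left and weight $w$ on the right. So $\dim\T\Theta^iG$ is independent of $i$, and $\Theta^i$ twists a system of eigenvalues by $\ell^i$. Since ranks cannot increase under reduction, every $p$-integral cusp form $F$ of level $N$ or $Np^2$ satisfies
\begin{equation}\label{semi}
r(F)\ge\dim\T\Theta^0\widetilde F.
\end{equation}
Suppose that $\T G$ is finite-dimensional and that $E_1,E_2,\dots$ are disjoint sets of eigensystems. If $G_i$ is the projection of $G$ to the generalized eigenspaces belonging to $E_i$, then
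\begin{equation}\label{add}
\dim\T G\ge\sum_i\dim\T G_i .
\end{equation}

\begin{lemma}\label{sep}
Let $F\in S_w(N,\chi)$ and $F'\in S_{w'}(N,\chi)$ be $p$-integral, with $2\le w,w'\le p$. If $\T\Theta^i\widetilde F$ and $\T\Theta^{i'}\widetilde F'$ have an eigensystem in common, then
\[
w'\in\{w,\ p+1-w,\ p+3-w\}.
\]
\end{lemma}

\begin{proof}
There are cuspidal eigenforms modulo $p$, of level $N$ and weights $w$ and $w'$, whose semisimple Galois representations differ by a twist with a power of the cyclotomic character $\omega$. We use the theorems of Deligne and Fontaine \cite[Theorems 2.5 and 2.6]{Ed}. They say that in weight $2\le w\le p+1$ the two characters of inertia at $p$ are either $\omega^{w-1},1$ or $\omega_2^{w-1},\omega_2^{p(w-1)}$, where $\omega_2$ has order $p^2-1$. In the second case they are not powers of $\omega$. So both eigenforms fall under the same case. Comparing the ratios of the two characters gives $w'-1\equiv\pm(w-1)$, modulo $p-1$ in the first case and modulo $p+1$ in the second.
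\end{proof}

Next we show that Hecke ranks survive reduction modulo most primes, even if the primes are only slightly larger than the weight. For a large constant $c_0\ge n_0$ and $j\geq 1$, define
\[
M_j:=\big((T_v\xi_j)[u]\big)_{u,v\le c_0j,\ \gcd(v,N)=1}.
\]
Let $r_p(j)$ be the rank of its reduction. If $p>c_0j$, then all indices are prime to $p$, and so
\begin{equation}\label{rp}
\dim\T\Theta^i\widetilde\xi_j\ge r_p(j)\qquad(i\in\Z).
\end{equation}

\begin{lemma}\label{bad}
Let $J\ge2N$ and let $\mathcal J$ be a set of positive integers not exceeding $2J$. For all but $O(J)$ primes $p>J$, we have
\[
\sum_{j\in\mathcal J}r_p(j)\ge\frac12\sum_{j\in\mathcal J}r(j).
\]
\end{lemma}

\begin{proof}
Write $\xi_j=\sum_hF_h$ as the sum of its $r(j)$ non-zero isotypic components. Then $(T_v\xi_j)[u]=\sum_hF_h[u]h[v]$. The $F_h$ are linearly independent, and so are the forms $\sum_{\gcd(v,N)=1}h[v]q^v$, which have level $N^3$. By the valence formula, both families remain independent after truncation at $q^{c_0j}$. Thus $M_j$ has rank $r(j)$.

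The entries of $4^jM_j$ are integers of $K$, all of whose conjugates are at most $\exp(O(j\log2j))$ in absolute value. A non-zero minor of size $r(j)$ therefore has norm at most $\exp(O(r(j)j\log2j))$. This minor is divisible by the $(r(j)-r_p(j))$-th power of the chosen prime of $K$ above $p$. Hence
\[
\sum_{p>J}\log p\sum_{j\in\mathcal J}\big(r(j)-r_p(j)\big)\ll J\log J\sum_{j\in\mathcal J}r(j).
\]
All terms on the left are non-negative, and the claim follows.
\end{proof}

\section{Idea of approach}\label{idea}

Choose a prime $p$ slightly larger than $\sqrt\nu$ and write $\nu=a+pb$. Modulo $p$, a Gegenbauer polynomial of degree $\nu$ is governed by a product of polynomials of degrees $a$ and $b$. Linearizing this product expresses $\widetilde\xi_\nu$ through twists of about $\sqrt\nu$ forms $\widetilde\xi_j$, with $j$ of size about $\sqrt\nu$. By Lemma \ref{sep} these twists have different eigensystems, so their Hecke ranks add up. A bound $r(j)\ge j^\theta$ should thus turn into $r(\nu)\ge\nu^{\frac{1+\theta}2}$, up to logarithms, and iterating drives the exponent to $1$.

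To make this precise, let $J$ be large and let $I\subset(J,2J]$ be a set of $\lfloor\frac J{100}\rfloor$ consecutive integers. Put $I_\eps:=\{j\in I:j\equiv\eps\pmod2\}$. Given $a\in I$, call an integer $b$ \emph{admissible} if
\[
\frac J{50}\le b\le\frac J{10}\qquad\text{and}\qquad a+b\equiv\eps\pmod2.
\]
For $j\in I_\eps$ and admissible $b$, we then have
\begin{equation}\label{ranges}
j\equiv a+b\pmod 2,\qquad|a-j|+2\lambda\le b<a.
\end{equation}

\begin{proposition}\label{key}
Suppose that $J$ and $\frac pJ$ are sufficiently large, with $p$ prime, and let $a\in I$. There exist integers $R_j(b)\ge0$, for $j\in I_\eps$ and admissible $b$, with the following properties.
\begin{enumerate}
\item For every admissible $b$, we have $r(a+pb)\ge\sum_{j\in I_\eps}R_j(b)$.
\item For every $j\in I_\eps$, we have $R_j(b)\ge\frac13r_p(j)$ for all but at most $2\lambda$ admissible $b$.
\end{enumerate}
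\end{proposition}

We prove this in Section \ref{jac} for case (J) and in Section \ref{trip} for case (B). First we draw the consequences. Let
\[
S(X):=\sum_{\substack{X<\nu\le2X\\ \nu\equiv\eps\ (\mathrm{mod}\ 2)}}r(\nu).
\]

\begin{proposition}\label{iterate}
There exists $C>0$ such that, for large $X$,
\begin{equation}\label{Sbound}
S(X)\ge X^2\exp\left(-C(\log\log X)^2\right).
\end{equation}
Moreover, $r(\nu)\ge X\exp(-C(\log\log X)^2)$ for all but $O(\frac X{\log X})$ of the $\nu\in(X,2X]$ with $\nu\equiv\eps\pmod2$.
\end{proposition}

\begin{proof}
Set
\[
J:=\frac{\sqrt X}{\log X},\qquad P:=\frac{20X}J=20J(\log X)^2,
\]
and let $p$ run through the primes in $(P,2P]$. Choose $I$ such that $S_I:=\sum_{j\in I_\eps}r(j)\gg S(J)$. Call a triple $(p,a,b)$, with $a\in I$ and $b$ admissible, \emph{bad} if $r(a+pb)<\frac1{12}S_I$.

We first bound the number of bad triples. Fix $p$ and $a$. By Proposition \ref{key} (2), the sum of $r_p(j)$ over all pairs $(j,b)$ with $R_j(b)<\frac13r_p(j)$ is at most $2\lambda\sum_{j\in I_\eps}r_p(j)$. So for all but at most $4\lambda$ values of $b$, the exceptional $j$ carry at most half of $\sum_{j\in I_\eps}r_p(j)$. For these $b$, part (1) gives
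\[
r(a+pb)\ge\frac16\sum_{j\in I_\eps}r_p(j).
\]
By Lemma \ref{bad}, this is at least $\frac1{12}S_I$ for all but $O(J)$ primes. The number of bad triples is therefore $\ll J^3+PJ\ll J^3$.

Next we show that most $\nu$ come from many triples. Let $Z(\nu)$ be the number of $p$ such that the least non-negative residue of $\nu$ modulo $p$ lies in $I$. Put $Z_0:=\sum_p\frac{|I|}p\asymp\frac J{\log X}$. Expand the indicator function of $I$ modulo $p$ into additive characters. Its Fourier coefficients have square sum $\frac{|I|}p$, and the fractions $\frac sp$ with $0<s<p$ are $(2P)^{-2}$-spaced. The dual form of the large sieve \cite[Theorem 7.7]{IK} gives
\[
\sum_{X<\nu\le2X}(Z(\nu)-Z_0)^2\ll\left(X+P^2\right)Z_0.
\]
Hence $Z(\nu)\ge\frac12Z_0$, with $O(\sqrt X(\log X)^4)$ exceptions.

Let $\nu\in(X,2X]$ with $\nu\equiv\eps\pmod2$. For each $p$ counted by $Z(\nu)$, write $\nu=a+pb$ with $a\in I$. Then $\frac J{40}-1\le b\le\frac J{10}$, so $b$ is admissible. The number of $\nu$ with $Z(\nu)\ge\frac12Z_0$ for which all these triples are bad is $\ll J^3/Z_0\ll\frac X{\log X}$. We conclude that, with $O(\frac X{\log X})$ exceptions,
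\begin{equation}\label{step}
r(\nu)\gg S(J).
\end{equation}

Summing over $\nu$ gives $S(X)\gg XS(J)$, that is,
\[
\frac{S(X)}{X^2}\gg\frac1{(\log X)^2}\,\frac{S(J)}{J^2}.
\]
After $O(\log\log X)$ applications of this inequality, the argument of $S$ lies in a fixed bounded range, in which $S\ge1$ by Lemma \ref{seed}. This proves \eqref{Sbound}. Inserting \eqref{Sbound} for $J$ into \eqref{step} and enlarging $C$ gives the second claim.
\end{proof}

\section{Jacobi forms}\label{jac}

In this section we are in case (J), so $\lambda\ge2$ is an integer.

\subsection{A linearization formula}
Define $\gamma_j(a,b)\in\Q$ by
\[
C_a^\lambda U_b=\sum_{j\equiv a+b\ (\mathrm{mod}\ 2)}\gamma_j(a,b)\,d^{\frac{a+b-j}2}\,C_j^\lambda .
\]
By orthogonality, only $a-b\le j\le a+b$ contribute. If $a+b\le p-\lambda$, then the leading coefficients of these $C_j^\lambda$ are prime to $p$, so the $\gamma_j(a,b)$ are $p$-integral.

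\begin{lemma}\label{poly}
Fix $a$ and $j$. For $b\equiv a+j\pmod2$ with $|a-b|\le j\le a+b-2\lambda+2$, we have
\[
\gamma_j(a,b)=\frac{(-1)^{\lambda-1}}{4^{\lambda-1}}\binom{2\lambda-2}{\lambda-1}\frac{j+\lambda}{(j+1)_{2\lambda-1}}\,(b+1)^{2\lambda-2}+Q_{a,j}(b).
\]
Here $Q_{a,j}$ is a polynomial of degree at most $2\lambda-4$, whose coefficients are $p$-integral for every prime $p\ge j+2\lambda$.
\end{lemma}

\begin{proof}
Put $d=1$ and $t=x+x^{-1}$. By \eqref{geg}, for $u\equiv a\pmod 2$ with $|u|\le a$, the coefficient of $x^u$ in $C_a^\lambda$ is
\[
G(u):=\binom{\frac{a+u}2+\lambda-1}{\lambda-1}\binom{\frac{a-u}2+\lambda-1}{\lambda-1}=\frac1{4^{\lambda-1}(\lambda-1)!^2}\prod_{i=1}^{\lambda-1}\left((a+2i)^2-u^2\right).
\]
We have $(x-x^{-1})U_n=x^{n+1}-x^{-n-1}$. So for $n\equiv a+b\pmod 2$ with $|a-b|\le n\le a+b$, the coefficient of $U_n$ in $C_a^\lambda U_b$ is $G(n-b)$. The connection formula \cite[18.18.16]{DLMF} reads $U_n=\sum_{s=0}^{\lambda-1}\beta_s(n-2s)C_{n-2s}^\lambda$, where terms with $2s>n$ are omitted and
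\[
\beta_s(j):=(-1)^s\binom{\lambda-1}s\frac{(\lambda-1)!\,(j+\lambda)}{(j+s+1)_\lambda}.
\]
Therefore
\begin{equation}\label{gam}
\gamma_j(a,b)=\sum_{s=0}^{\lambda-1}\beta_s(j)\,G\big((j+2s+1)-(b+1)\big).
\end{equation}
Induction on $n$ gives $\sum_s(-1)^s\binom ns\frac1{(y+s)_l}=\frac{(l)_n}{(y)_{l+n}}$. This yields
\[
\sum_s\beta_s(j)=\frac{(2\lambda-2)!\,(j+\lambda)}{(j+1)_{2\lambda-1}}.
\]
Splitting $j+2s+1=(j+s+1)+s$ and using $\lambda\ge2$, it also yields
\[
\sum_s\beta_s(j)(j+2s+1)=(\lambda-1)!\,(j+\lambda)\,\frac{(\lambda-1)_{\lambda-1}-(\lambda-1)(\lambda)_{\lambda-2}}{(j+2)_{2\lambda-2}}=0.
\]
Since $G$ is even of degree $2\lambda-2$, the claim follows by expanding \eqref{gam} in powers of $b+1$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
By Proposition \ref{iterate} and a dyadic decomposition, it suffices to prove Proposition \ref{key} in case (J). We may assume that $p\nmid m$.

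Let $t,d\in\F_p$ and $Q(X):=1-tX+dX^2$. In $\F_p[[X]]$ we have
\[
Q(X)^{-\lambda}=Q(X)^{p-\lambda}\,Q(X^p)^{-1}.
\]
The polynomial $Q^{p-\lambda}$ has degree less than $2p$ and agrees with $Q^{-\lambda}$ modulo $X^p$. Its coefficient of $X^{p-\lambda+s}$ is $d^s$ times its coefficient of $X^{p-\lambda-s}$. With $\nu:=a+pb$ and $a':=p-2\lambda-a$, we obtain
\begin{equation}\label{lucasJ}
C_\nu^\lambda=C_a^\lambda\,U_b+d^{a+\lambda}\,C_{a'}^\lambda\,U_{b-1}
\end{equation}
as functions on $\F_p^2$. Linearizing both products gives
\begin{equation}\label{split}
\Theta^0\widetilde\xi_\nu=\sum_{|l-a|\le b}\gamma_l(a,b)(m\Theta)^{\frac{a+b-l}2}\widetilde\xi_l+\sum_{|l-a'|\le b-1}\gamma_l(a',b-1)(m\Theta)^{a+\lambda+\frac{a'+b-1-l}2}\widetilde\xi_l,
\end{equation}
where $l\equiv\eps\pmod2$. Every term has weight congruent to $w_\nu$ modulo $p-1$. The weights $w_l$ are less than $\frac p2$ in the first sum, and lie in $(\frac p2,p]$ in the second.

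For $j\in I_\eps$, put $i:=\frac{a+b-j}2$ and let $E_j$ be the set of eigensystems occurring in $\T\Theta^i\widetilde\xi_j$. By Lemma \ref{sep}, the $E_j$ are pairwise disjoint. Let $R_j(b)$ be the dimension of the module generated by the $E_j$-component of \eqref{split}. Part (1) of Proposition \ref{key} then follows from \eqref{semi} and \eqref{add}.

For part (2), we have to control cancellation between the two sums. By Lemma \ref{sep}, only three terms contribute to the $E_j$-component. They are $l=j$ in the first sum and
\[
l=j_\pm:=p-2\lambda-j\pm1
\]
in the second. The exponent of $m\Theta$ in the term $l=j_\pm$ equals $i+j+\lambda-\frac{1\pm1}2$. Put $\eta:=\Theta^0\widetilde\xi_j$, and let $\eta_\pm$ be the projection of $(m\Theta)^{j+\lambda-\frac{1\pm1}2}\widetilde\xi_{j_\pm}$ to the generalized eigenspaces whose eigensystems occur in $\T\eta$. These three series do not depend on $b$, and
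\[
R_j(b)=\dim\T\,V(b),\qquad V(b):=\gamma_j(a,b)\,\eta+\sum_\pm\gamma_{j_\pm}(a',b-1)\,\eta_\pm .
\]

By \eqref{ranges}, Lemma \ref{poly} applies to all three coefficients; note that $j_\pm+2\lambda\le p$. Hence $V(b)$ is a polynomial in $b$ of degree at most $2\lambda-2$. Consider its coefficient of $b^{2\lambda-3}$. The two factors $\gamma_{j_\pm}(a',b-1)$ have no such term, because of the shift in $b$. In $\gamma_j(a,b)$ the coefficient of $b^{2\lambda-3}$ is $2\lambda-2$ times the leading one, and so it is a unit modulo $p$. The coefficient of $b^{2\lambda-3}$ in $V(b)$ is thus a non-zero multiple of $\eta$.

Suppose that $R_j(b)<\frac13r_p(j)$ for $2\lambda-1$ admissible values of $b$. These are distinct modulo $p$. By Lagrange interpolation, $\eta$ lies in the span of the corresponding $V(b)$. This span has dimension at most three, so three of the $V(b)$ suffice. It follows that $\dim\T\eta<r_p(j)$, contradicting \eqref{rp}. This proves part (2), and hence the theorem. \qed

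\section{Triple products}\label{trip}

We now turn to case (B) and write $\lambda=\alpha+\frac12$, where $\alpha:=\kappa-1\ge0$.

\subsection{Proof of Proposition \ref{key} for Rankin--Cohen brackets}
This time, define $\gamma_j(a,b)$ by
\[
C_a^\lambda\,C_b^{1/2}=\sum_{j\equiv a+b\ (\mathrm{mod}\ 2)}\gamma_j(a,b)\,d^{\frac{a+b-j}2}\,C_j^\lambda .
\]
Again only $a-b\le j\le a+b$ contribute. The coefficients are $p$-integral if $p>2(a+b+\lambda)$.

\begin{lemma}\label{krylov}
Fix $a$ and $j$, and let $p>4(a+j+2\alpha+1)$ be prime. Among the $b\equiv a+j\pmod2$ with $|a-j|\le b\le a+j+2\alpha$, at most $\alpha$ satisfy $\gamma_j(a,b)\equiv0\pmod p$.
\end{lemma}

\begin{proof}
Let $A:=a+\alpha$ and $B:=j+\alpha$. For $s\ge0$, put
\[
u_s:=\left(1-x^2\right)^sP_A^{(s)}(x)P_B^{(s)}(x).
\]
Up to a $p$-adic unit, $u_\alpha$ equals $(1-x^2)^\alpha C_a^\lambda(2x,1)C_j^\lambda(2x,1)$. Write $u_\alpha=\sum_be_bP_b$, with $p$-integral $e_b$. By parity and orthogonality, only the $\min(a,j)+\alpha+1$ values of $b$ in the statement occur. Computing $\int_{-1}^1u_\alpha P_b\,dx$ in two ways shows that $e_b$ is a unit times
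\[
\gamma_j(a,b)\int_{-1}^1\left(1-x^2\right)^\alpha C_j^\lambda(2x,1)^2dx.
\]
The integral is $p$-integral. So it suffices to show that at least $\min(a,j)+1$ of the $e_b$ are non-zero modulo $p$.

The $P_b$ are eigenfunctions of $\mathcal Du:=((1-x^2)u')'$. Hence the number of non-zero $e_b$ modulo $p$ is at least the dimension of the span of the $\mathcal D^iu_\alpha$ modulo $p$. Set $A_s:=(A-s)(A+s+1)$, and define $B_s$ likewise. Legendre's equation gives
\[
\left(\left(1-x^2\right)^{s+1}P_A^{(s+1)}\right)'=-A_s\left(1-x^2\right)^sP_A^{(s)}.
\]
From this and the product rule, we obtain
\begin{align*}
\mathcal Du_s&=2u_{s+1}-(A_s+B_s+2s)u_s-2sxu_s'&&(s\ge0),\\
A_{s-1}B_{s-1}u_{s-1}&=u_{s+1}-2sxu_s'&&(s\ge1).
\end{align*}
Thus $\mathcal Du_0=2u_1-(A_0+B_0)u_0$, and for $s\ge1$,
\[
\mathcal Du_s=u_{s+1}-(A_s+B_s+2s)u_s+A_{s-1}B_{s-1}u_{s-1}.
\]
Since $P_A^{(s)}(1)=\frac{(A+s)!}{2^ss!(A-s)!}$, the reduction of $u_s$ vanishes to order exactly $s$ at $x=1$, for $s\le\min(A,B)$. These $u_s$ are therefore linearly independent modulo $p$. By the recursion, so are the $\mathcal D^iu_\alpha$ with $0\le i\le\min(A,B)-\alpha=\min(a,j)$.
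\end{proof}

With $Q$ as in Section \ref{jac}, we now have
\[
Q(X)^{-\lambda}=Q(X)^{\frac{p-1}2-\alpha}\,Q(X^p)^{-\frac12}
\]
in $\F_p[[X]]$. The first factor on the right is a polynomial of degree less than $p$. Hence
\begin{equation}\label{lucasB}
C_{a+pb}^\lambda=C_a^\lambda\,C_b^{1/2}
\end{equation}
as functions on $\F_p^2$, and so
\[
\Theta^0\widetilde\xi_{a+pb}=\sum_{\substack{|l-a|\le b\\ l\equiv a+b\ (\mathrm{mod}\ 2)}}\gamma_l(a,b)\,\Theta^{a+b-l}\widetilde\xi_l .
\]
All weights $w_l$ are less than $\frac p2$. By Lemma \ref{sep}, no two terms share an eigensystem. Set $R_j(b):=r_p(j)$ if $\gamma_j(a,b)\not\equiv0\pmod p$, and $R_j(b):=0$ otherwise. Part (1) of Proposition \ref{key} follows from \eqref{semi}, \eqref{add}, and \eqref{rp}. Part (2) follows from \eqref{ranges} and Lemma \ref{krylov}. \qed

\subsection{Proof of Theorem \ref{triple}}
We construct one form of weight $k$ and level $Np^2$ whose reduction contains many brackets at once. Write $k=2\kappa+2\mu$. Let $J>\mu$, and assume that $J$ and $\frac pJ$ are sufficiently large.

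Let $\Phi\in\F_p[y]$ be the quotient in the division of $\sum_{\mu\le j\le2J}C_j^\lambda(y,1)$ by $C_\mu^\lambda(y,1)$. Then
\begin{equation}\label{Phi}
\Phi(y)\,C_\mu^\lambda(y,1)=\sum_{0\le j\le2J}\delta_j\,C_j^\lambda(y,1),\qquad\text{with }\delta_j=1\text{ for }j\ge\mu.
\end{equation}
Choose a function $W:\F_p^2\to\Z$ that is invariant under scaling by $\F_p^\times$, vanishes if $n_1+n_2=0$, and otherwise satisfies
\[
W(n_1,n_2)\equiv\Phi\left(\frac{2(n_2-n_1)}{n_1+n_2}\right)\pmod p.
\]
Define
\[
F:=\sum_{n_1,n_2\ge1}W(n_1,n_2)\,f[n_1]\,g[n_2]\,C_\mu^\lambda\left(2(n_2-n_1),(n_1+n_2)^2\right)q^{n_1+n_2}.
\]

Let $\psi$ run through the Dirichlet characters modulo $p$, and let $\psi_0$ be the principal one. By its invariance, $W$ is a linear combination of the functions
\[
\psi(n_1)\overline\psi(n_2),\qquad(1-\psi_0(n_1))\psi_0(n_2),\qquad\psi_0(n_1)(1-\psi_0(n_2)).
\]
Put $f_\psi:=\sum_n\psi(n)f[n]q^n\in S_\kappa(Np^2,\chi_f\psi^2)$, and likewise for $g$. Then $F$ is a linear combination of the brackets
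\begin{equation}\label{brackets}
\big[f_\psi,g_{\overline\psi}\big]_\mu,\qquad\big[f-f_{\psi_0},g_{\psi_0}\big]_\mu,\qquad\big[f_{\psi_0},g-g_{\psi_0}\big]_\mu .
\end{equation}
In particular, $F\in S_k(Np^2,\chi_f\chi_g)$.

We claim that $\mathcal N(p)\ge r(F)$. If a newform $h$ occurs in $F$, then one of the brackets \eqref{brackets} has a non-zero Petersson product with a form in the $h$-isotypic space. The sum \eqref{RC} is unchanged when $D$ is replaced by the Maass--Shimura raising operator (see \cite{Za}). So the trilinear period integral does not vanish identically on
\[
(\pi_f\otimes\psi)\times(\pi_g\otimes\overline\psi)\times\pi_{\overline h}
\]
for some $\psi$, where $\pi_f$ is the automorphic representation generated by $f$. Harris and Kudla \cite{HK} proved the following for cuspidal automorphic representations $\pi_1,\pi_2,\pi_3$ of $\GL_2$ whose central characters have trivial product: if the period integral is not identically zero, then $L(\frac12,\pi_1\times\pi_2\times\pi_3)\ne0$. The twists by $\psi$ and $\overline\psi$ cancel in this $L$-function, which proves the claim.

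On the other hand, \eqref{Phi} and homogeneity give
\[
\widetilde F=\sum_{0\le j\le2J}\delta_j\,\Theta^{\mu-j}\widetilde\xi_j .
\]
By Lemma \ref{sep}, no two terms share an eigensystem. So \eqref{semi}, \eqref{add}, and \eqref{rp} yield
\begin{equation}\label{transfer}
\mathcal N(p)\ge r(F)\ge\sum_{J<j\le2J}r_p(j).
\end{equation}

For the first assertion of the theorem, take $J$ to be a small constant multiple of $p$. By Lemma \ref{seed}, we have $r_p(j)\ge1$ for $\gg J$ of the $j$ in \eqref{transfer}. Thus $\mathcal N(p)\gg p$.

For the second, let $p\in(P,2P]$ and take $J:=P(\log P)^{-2}$. By Lemma \ref{bad}, the right-hand side of \eqref{transfer} is at least $\frac12S(J)$ for all but $O(J)$ of these primes. By \eqref{Sbound}, we have
\[
\tfrac12S(J)\ge p^2\exp\left(-C(\log\log p)^2\right)
\]
for a suitable $C$. Summing the number of exceptional primes over dyadic ranges finishes the proof. \qed

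\end{document}
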